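\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem*{ThmD}{Theorem D}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newfont{\cyr}{wncyr10 scaled 1100}
\newcommand{\Sha}{\mbox{\cyr{X}}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\p}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\RG}{\mathbf R\Gamma}
\newcommand{\an}{\mathrm{an}}
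\newcommand{\mot}{\mathrm{mot}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\BK}{\mathrm{BK}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Char}{char}

\begin{document}

\title[Tame heights and the TNC for modular motives]{Tame heights and the Tamagawa number conjecture for motives of modular forms in analytic rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform of even weight $k\geq4$, level $\Gamma_0(N)$ and analytic rank $1$, and let $\p$ be any prime of its Hecke field. Assume that the $\p$-adic Abel--Jacobi class of the Heegner cycle of $f$ is non-zero, as the Tamagawa number conjecture presupposes. We prove that the $\p$-part of this conjecture for the motive of $f$ follows from Kato's main conjecture, and is equivalent to it if the Galois image is large. There is no condition on the weight, the level, the reduction at $p$ or the residual representation; $p=2$ is allowed; and nothing is assumed about $p$-adic heights or logarithms. From known cases of the main conjecture we deduce the $\p$-part for forms of arbitrary even weight $k\geq4$ and arbitrary reduction at $p$, and for almost all $\p$ if $f$ has a non-split Steinberg prime. This extends a theorem of Longo and Vigni. The proof rests on a Gross--Zagier formula for tamely ramified characters.
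\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Bloch and Kato (\cite{BK}) conjectured an exact formula for the leading term of the $L$-function of a motive. In the form given to it by Fontaine and Perrin-Riou (\cite{FPR}), this Tamagawa number conjecture (TNC) splits into one assertion for each prime $\p$ of the coefficient field, which we call the $\p$-TNC. For the motive of a newform of even weight $k\geq4$ and analytic rank $1$, Longo and Vigni (\cite[Theorem B]{LV}) proved it above ordinary primes $p\geq5$ such that $k\equiv2\pmod{2(p-1)}$. They require square-free level, big image, residual ramification at the bad primes, absence of congruences and $a_p\not\equiv1$. They also assume that certain Abel--Jacobi maps are injective and that certain regulator maps, one of them integral, are bijective.

We show that, once the Heegner class is non-zero, the $\p$-TNC in analytic rank $1$ is a consequence of Kato's main conjecture for \emph{every} such newform and \emph{every} prime $\p$.

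\subsection{The $\p$-TNC in analytic rank $1$}

\subsubsection{The motive and its invariants}

Let $f\in S_k(\Gamma_0(N))$ be a newform of weight $k=2r\geq4$ with Hecke field $F$, and let $\MM$ be the self-dual twist of its motive. Throughout the paper we assume that $r_\an(\MM)=1$, that is, $L(f,s)$ has a simple zero at $s=r$. Let $\p\,|\,p$ be a prime of $F$. The following objects are defined in Section \ref{sec-TNC}.
\begin{itemize}
\item The $\p$-adic realization $V$ of $\MM$ and its Bloch--Kato Selmer group $H^1_f(\Q,V)$.
\item The Heegner cycle $Z_f$ attached to an imaginary quadratic field $K$ with $L(f^K,r)\neq0$, and its Abel--Jacobi class $y_\p\in H^1_f(\Q,V)$. The field $K$ does not depend on $\p$.
\item The number $\LL=L_S'(f,r)/(\Omega\cdot\Reg)\in F^\times$, where $\Reg$ is the height of $Z_f$.
\item The integer $\BK_\p$ that the TNC predicts for $\ord_\p(\LL)$, in terms of the Shafarevich--Tate group, local volumes, torsion and the index of $y_\p$.
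\item The quotient $\lambda_\p$ of the two sides of Kato's main conjecture for $V$. It lies in the fraction field of the cyclotomic Iwasawa algebra $\Lambda$, and the main conjecture says that $\lambda_\p\in\Lambda^\times$. It has no pole at the trivial character; we write $\lambda_\p(0)$ for its value there.
\end{itemize}

\subsubsection{Assumptions}

The statement of the TNC presupposes that the regulator maps
\[ \reg_{L,\p}:H^1_\mot(L,\MM)\otimes_FF_\p\longrightarrow H^1_f(L,V) \]
over number fields $L$ are bijective (see \cite[Section 2]{LV}). Since $Z_f$ has non-zero height, this implies $y_\p\neq0$. Our formula needs only this consequence.

We say that $\p$ has \emph{large image} if $p$ is odd and the image of $G_{\Q(\mu_{p^\infty})}$ in $\mathrm{GL}(V)$ contains a conjugate of $\SL_2(\Z_p)$. If $f$ has no complex multiplication, this holds for all but finitely many $\p$ (\cite{Ribet}).

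\subsubsection{Statements}

\begin{ThmA}
Let $\p$ be any prime of $F$.
\begin{enumerate}
\item One has $y_\p\neq0$ if and only if $\dim H^1_f(\Q,V)\leq1$ and $\lambda_\p(0)\neq0$.
\item If $y_\p\neq0$, then $H^1_f(\Q,V)=F_\p\,y_\p$ and
\[ \ord_\p(\LL)-\BK_\p=\ord_\p\bigl(\lambda_\p(0)\bigr). \]
\end{enumerate}
\end{ThmA}

\begin{ThmB}
Let $\p$ be any prime of $F$ such that $\reg_{K,\p}$ is injective.
\begin{enumerate}
\item $H^1_\mot(\Q,\MM)=F\cdot Z_f$ and $\reg_{\Q,\p}$ is bijective.
\item Kato's main conjecture for $V$ implies the $\p$-TNC for $\MM$.
\item If $\p$ has large image, then $\BK_\p\leq\ord_\p(\LL)$, and the $\p$-TNC for $\MM$ is equivalent to Kato's main conjecture for $V$.
\end{enumerate}
\end{ThmB}

Next we insert known cases of the main conjecture. Write $\bar\rho$ for the residual representation of $V$. Call a prime $q$ \emph{non-split Steinberg} if $q\,\|\,N$ and $a_q(f)=-q^{r-1}$.

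\begin{ThmC}
Suppose that $\p$ has large image and that one of the following holds:
\begin{enumerate}
\item[(a)] $p\geq5$, $p\nmid N$, $f$ is ordinary at $\p$ and $k\equiv2\pmod{2(p-1)}$;
\item[(b)] $p>k$, $p\nmid N$, $f$ is non-ordinary at $\p$, $a_p(f)^2\neq4p^{k-1}$, $N$ is square-free and $f$ has a non-split Steinberg prime;
\item[(c)] $\bar\rho$ is ramified at a non-split Steinberg prime $q\not\equiv0,-1\pmod p$, and the semisimplification of $\bar\rho|_{G_{\Q_p}}$ is not a twist of $1\oplus\bar\chi_{\mathrm{cyc}}$.
\end{enumerate}
Then $y_\p\neq0$ if and only if $\dim H^1_f(\Q,V)\leq1$, and in this case $\ord_\p(\LL)=\BK_\p$. In particular, the $\p$-TNC holds if $\reg_{K,\p}$ is injective.

If $f$ has a non-split Steinberg prime, these conclusions hold for all but finitely many $\p$.
\end{ThmC}

Case (a) covers the pairs $(f,p)$ of \cite[Theorem B]{LV}, without the hypotheses on the level, on ramification, on congruences, on $a_p$ modulo $\p$ and on the surjectivity of regulators. In case (c) the weight is unrestricted and any power of $p$ may divide $N$.

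\subsubsection{What is not proved}

We do not prove that $r_\an(\MM)=1$ implies $y_\p\neq0$, and we prove no case of the main conjecture. By Theorem A, these are the only two obstacles to the leading term formula in analytic rank $1$ at all primes.

\subsection{A tame formula of Gross--Zagier type}

\subsubsection{Statement}

To suitable elements $\sigma\in G_\Q$, called admissible, we attach a bilinear form $h_\sigma$ on $H^1_f(\Q,V)$. It is the limit of the heights modulo $p^n$ defined by characters of prime conductor $\ell_n$, where $\Fr_{\ell_n}\to\sigma$. Let $\theta_n$ be the Mazur--Tate element of $f$ at $\ell_n$ and $\partial\theta_n$ its first derivative; see \S\ref{MT-subsec}.

\begin{ThmD}
For every $\p$ and every admissible $\sigma$,
\[ \lim_{n\to\infty}\partial\theta_n=\pm\det(1-\sigma\,|\,V)\cdot\LL\cdot h_\sigma(y_\p,y_\p). \]
\end{ThmD}

\subsubsection{Strategy of proof}

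The plan of combining a complex Gross--Zagier formula, a $p$-adic one and a main conjecture is due to Perrin-Riou (\cite{PR}; see also \cite{Kob}). It requires the $p$-adic height to be non-zero, which is not known, and it depends on the reduction of $f$ at $p$. We replace the cyclotomic character by tame characters that are trivial at $p$ and at all bad primes. There are three steps.
\begin{enumerate}
\item The height $h_\sigma$ is an explicit function of $\sigma$, and these heights span all symmetric forms (Section \ref{sec-heights}). So non-degeneracy can be arranged.
\item Theorem D is proved by comparing an analytic and a geometric kernel (Section \ref{sec-GZ}). The comparison follows Perrin-Riou (\cite{PR}) and Nekov\'a\v r (\cite{Nek95}), with $\ell_n$ in the role of $p$. No local height at a bad prime or at $p$ occurs.
\item We deform $V$ in the cyclotomic direction and in several tame directions at once. By (1), the second cohomology group is then supported in codimension at least $2$ near the origin. Hence the quotient of the two sides of the main conjecture is regular there, and its value can be computed along a tame line (Section \ref{sec-proof}).
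\end{enumerate}
Tame heights and their conjectural relation with modular symbols go back to Mazur and Tate (\cite{MT}). Limits over auxiliary primes come from the method of Taylor and Wiles (\cite{TW}); Sweeting (\cite{Sweeting}) applied them to Euler systems. The passage from a derivative of Kato's element to a leading term formula is in the spirit of \cite{BKS}.

\subsection{Relation to the existing literature}

The closest results are \cite{LV} and its sequel by Longo, Pati and Vigni (\cite{LPV}), which treats ordinary primes $p>k+1$ and square-free level under ramification hypotheses. Both go through Kolyvagin's conjecture, which Da Ronche (\cite{DR}) has studied at non-ordinary primes. Other approaches to rank $1$ use the formula of Bertolini--Darmon--Prasanna (\cite{Thackeray}) or Perrin-Riou's conjecture on Kato's class (\cite{BDV}, \cite{Kim}). They see the Heegner class through its localization at $p$, which in higher weight is not known to be non-zero even when $y_\p\neq0$. For forms with complex multiplication, see \cite{Castella}. For elliptic curves over $\Q$, the full formula in rank at most $1$ is announced in \cite{OA}.

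The implication from $y_\p\neq0$ to Selmer rank $1$ is due to Nekov\'a\v r (\cite{Nek92}) under restrictions on $p$, and converse results appear in \cite{LV} and \cite{Kim}. Our proof of part (1) of Theorem A does not use these. The cases of the main conjecture quoted in Theorem C are due to Xu (\cite{Xu}, extending \cite{SU}), Castella--Liu--Wan (\cite{CLW}) and Fouquet--Wan (\cite{FW}). These three preprints are used nowhere else.

\subsection{Notation and conventions}

We view $\bar\Q$ inside $\mathbb C$ and fix an embedding $\bar\Q\hookrightarrow\bar\Q_p$ inducing $\p$. Let $\cO$ be the valuation ring of $F_\p$ and $\varpi$ a uniformizer, with $\ord_\p(\varpi)=1$. Lengths are over $\cO$, and $(\cdot)^\vee$ is the Pontryagin dual. For a finite set of primes $\Sigma$, let $G_{L,\Sigma}$ be the Galois group of the maximal extension of $L$ unramified outside $\Sigma$ and $\infty$, and put $G_\Sigma=G_{\Q,\Sigma}$. A subscript $\Sigma$ on an $L$-function removes the Euler factors at $\Sigma$. Frobenius elements are arithmetic, and $\tau(\chi)$ is the Gauss sum of $\chi$.

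We often consider sequences $x_n$ in $\bar\Q_p$ that are defined only modulo $p^{n-c}$, with $c$ independent of $n$. We write $x_n\approx x_n'$ if $x_n-x'_n\to0$. The word \emph{bounded} always means bounded independently of $n$.

\section{The TNC for motives of modular forms} \label{sec-TNC}

\subsection{The motive $\MM$}

Fix a multiple $N'$ of $N$ that is a product of two coprime integers $\geq3$. Let $X$ be the Kuga--Sato variety of dimension $k-1$ over the modular curve $X(N')$; it has good reduction outside $N'$. Then $\MM$ is the $f$-part of level $\Gamma_0(N)$ of $h^{k-1}(X)(r)$ (\cite{Scholl}). Poincar\'e duality on $X$ gives a perfect alternating pairing $\langle\cdot,\cdot\rangle:\MM\times\MM\to F(1)$.

The form $f$ defines a basis $\omega_f$ of $\mathrm{Fil}^0\MM_{\mathrm{dR}}$. Fix a basis $\gamma$ of $\MM_{\mathrm B}^+$ and put $\Omega=\langle\gamma,\omega_f\rangle\in\R^\times$. Let $T\subset V$ be a Galois-stable lattice, scaled so that $T^+=\cO\gamma$, and let $T^*\subset V$ be its dual lattice under $\langle\cdot,\cdot\rangle$. Put $A=V/T$ and $A^*=V/T^*$.

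The representation $V$ is absolutely irreducible and is pure of weight $-1$ at every prime, including $p$ (Deligne, Carayol, Saito; see \cite{Saito}). Hence
\begin{equation} \label{purity}
H^0(\Q_q,V)=H^2(\Q_q,V)=0\ \text{ for all $q$},\qquad H^1(\Q_q,V)=0\ \text{ for $q\neq p$}.
\end{equation}
For the same reason $H^1_f(\Q_p,V)=H^1_g(\Q_p,V)$, and $\langle\log(\cdot),\omega_f\rangle$ identifies this space with $F_\p$. Define $\mu\in\Z$ by
\[ \bigl\langle\log H^1_f(\Q_p,T),\omega_f\bigr\rangle=\varpi^\mu\cO. \]
By local duality, $H^1_s=H^1(\Q_p,T^*)/H^1_f(\Q_p,T^*)$ is free of rank $1$ and
\begin{equation} \label{dual-exp}
\exp^*(H^1_s)=\varpi^{-\mu}\cO\cdot\omega_f.
\end{equation}

\subsection{Heegner cycles and Zhang's formula}

Fix an imaginary quadratic field $K$ of odd discriminant $-\delta<-4$ such that the primes dividing $N$ split in $K$ and $L(f^K,r)\neq0$. Here $f^K$ is the twist of $f$ by the character $\epsilon$ of $K$. Such fields exist by \cite{BFH}.

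Let $x$ be a point of $X(N')$ whose elliptic curve $E_x$ has complex multiplication by an order of $K$. The element $\sqrt{-\delta}$ of $\End(E_x)\otimes\Q$ defines a rational divisor class on $E_x\times E_x$. Applying Scholl's projector to its $(r-1)$-st power gives a homologically trivial cycle $\Gamma_x$ of codimension $r$ on $X$, supported in the fibre above $x$. An isogeny $E_x\to E_{x'}$ of degree $m$ carries $\Gamma_x$ to $m^{r-1}\Gamma_{x'}$.

For $c$ prime to $N'\delta$, let $Y_c$ be the sum of the $\Gamma_x$ over the points $x$ above the Heegner point of conductor $c$ on $X_0(N)$. It is defined over the ring class field $K_c$. Put $Z_c=\Tr_{K_c/K}Y_c$ and $Z=Z_1$. If $\ell\nmid N'$ splits in $K$, sorting the sublattices of $\ell$-power index in an ideal of $K$ by the ideal they generate gives
\begin{equation} \label{hecke-rel}
\sum_{j\geq0}\ell^{j(1-r)}\,T_{\ell^j}Z\cdot x^j=(1-x)^{-2}\sum_{j\geq0}Z_{\ell^j}\,x^j.
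\end{equation}

Fix a Hecke operator $\Pi=\sum_mc_mT_m$, with $c_m\in F$, that acts on $S_k(\Gamma_0(N))$ as the projector onto $f$. We require that each $m$ occurring in it be prime to $N'\delta$ and exactly divisible by a prime $q_0$ inert in $K$. To construct $\Pi$, choose an inert $q_0\nmid N'$ with $a_{q_0}(f)\neq0$, which is possible because $f$ has no complex multiplication by $K$. By strong multiplicity one there is a projector onto $f$ involving only indices prime to $q_0N'\delta$; multiply it by $a_{q_0}(f)^{-1}T_{q_0}$. Put
\[ Z_f=\Pi Z,\qquad\Reg=\tfrac12\langle Z_f,Z_f\rangle_K, \]
where $\langle\cdot,\cdot\rangle_K$ is the Gillet--Soul\'e height over $K$.

The Abel--Jacobi class $y=y_\p$ of $Z_f$ lies in $H^1_f(K,V)$, by purity and \cite[Theorem 3.1]{Nek00}. Since $H^1_f(\Q,V\otimes\epsilon)=0$ by \cite[Theorem 14.2]{Kato}, we have
\begin{equation} \label{K-Q}
y\in H^1_f(K,V)=H^1_f(\Q,V).
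\end{equation}

For $0<\nu<m\delta/N$ and $d\,|\,\nu$, put $\delta_2=(d,\delta)$ and $\delta_1=\delta/\delta_2$, and write $\epsilon=\epsilon_1\epsilon_2$ with $\epsilon_i$ of conductor $\delta_i$. Let $*$ denote Dirichlet convolution and $P_{r-1}$ the Legendre polynomial. Define
\begin{equation} \label{rho-def}
\rho_m(\nu,d)=\epsilon_1(d)\,\epsilon_2(-N\nu/d)\,(\epsilon_1*\epsilon_2)(m\delta-N\nu)\,P_{r-1}\Bigl(1-\frac{2N\nu}{m\delta}\Bigr).
\end{equation}
This is the coefficient in \cite[Ch. IV]{GZ}, summed over the ideal classes of $K$. Put $(g,g')_M=\int_{\Gamma_0(M)\backslash\mathfrak H}g\bar g'\,y^{k-2}dx\,dy$ and
\[ \Xi=\frac{2^{2k-1}\pi^k(f,f)_N}{(k-2)!\sqrt\delta}. \]
For homologically trivial cycles over a number field with disjoint supports and a place $v\nmid N'$, let $i_v$ be their intersection multiplicity on the smooth model of $X$. For a prime $q\nmid N'$, put $i_q=\sum_{v|q}f_vi_v$, where $f_v$ is the residue degree over $\mathbb F_q$.

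\begin{theorem}[S.-W. Zhang, Nekov\'a\v r] \label{zhang-thm}
There is $\kappa\in\Q^\times$ such that
\begin{enumerate}
\item $\langle Z_f,Z_f\rangle_K=\pm\kappa\cdot L'(f,r)L(f^K,r)/\Xi$;
\item if $m$ is prime to $N'$ and is not the norm of an ideal of $K$, then for all $q\nmid N'\delta$
\[ i_q(Z,T_mZ)=\kappa\,m^{r-1}\sum_{\nu,d}\rho_m(\nu,d)\ord_q(\nu/d^2). \]
\end{enumerate}
\end{theorem}

\begin{proof}
Zhang normalizes the cycles by the degree of $X(N')\to X_0(N)$ and by their self-intersection in the fibres; up to sign, $\kappa$ is the product of these two numbers. Part (1) is \cite[Corollary 0.3.2]{Zhang} for the trivial character. Part (2) is the computation of the finite local heights in its proof (\cite[\S\S3--4]{Zhang}); see also \cite[Ch. II]{Nek95}.
\end{proof}

From now on $S$ is a finite set of primes containing those that divide $N'\delta p$, and
\[ \LL=\frac{L_S'(f,r)}{\Omega\cdot\Reg}. \]
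By part (1) and Shimura's period relations (\cite{Shimura77}), $\LL\in F^\times$, and its conjugates are the corresponding numbers for the conjugates of $f$.

\subsection{The leading term formula}

Suppose that $y$ is a basis of $H^1_f(\Q,V)$. Define $i(T)\in\Z$ by requiring that $\varpi^{-i(T)}y$ generate the image of $H^1_f(\Q,T)$, and define $i(T^*)$ likewise. Let $\Sha(A)$ be the quotient of $H^1_f(\Q,A)$ by its divisible part. Put
\begin{align}
B&=\len\Sha(A)+\sum_{v\in S\cup\{\infty\}}\len H^1(\Q_v,T)_\tors-\len H^0(\Q,A)-\len H^0(\Q,A^*), \label{B-def}\\
\BK_\p&=B-\mu-i(T)-i(T^*). \notag
\end{align}
The sum over $v$, minus $\mu$, is the valuation of the product of the local volumes of Bloch and Kato. If $Z_f$ is a basis of $H^1_\mot(\Q,\MM)$, the $\p$-TNC is the equality
\begin{equation} \label{TNC}
\ord_\p(\LL)=\BK_\p
\end{equation}
(\cite[Conjecture 5.15]{BK}; see \cite{FPR} for the equivalence with the formulation by determinants). The difference of the two sides does not depend on $S$.

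\begin{remark}
We never need to evaluate $\mu$. The factor $(r-1)!$ that \cite{LV} places on the analytic side belongs, in the present normalization, to the local term at $p$ (compare \cite[Theorem 4.2]{BK}).
\end{remark}

\subsection{Kato's zeta elements}

Let $\Q_\infty/\Q$ be the cyclotomic $\Z_p$-extension and put $\Lambda=\cO[[\Gal(\Q_\infty/\Q)]]=\cO[[t_0]]$. Consider the real abelian fields $L$ of $p$-power degree in which every prime of $S$ splits completely. Put $\Delta_L=\Gal(L/\Q)$, let $\Sigma_L$ be the union of $S$ and the set of primes ramified in $L$, and write
\[ \mathbf H^i_L=H^i\bigl(G_{\Sigma_L},T^*\otimes\Lambda[\Delta_L]\bigr) \]
for the Iwasawa cohomology over $L\Q_\infty$.

\begin{theorem}[Kato] \label{kato-thm}
The $\Lambda$-module $\mathbf H^2_\Q$ is torsion and $\mathbf H^1_\Q$ is torsion-free of rank $1$. If $S$ is large enough, there are a constant $c$ and classes $\mathbf z_L\in p^{-c}\mathbf H^1_L$, with $\mathbf z_\Q\neq0$, having the following properties.
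\begin{enumerate}
\item Let $z$ be the image of $\mathbf z_L$ at a finite layer $L'$ of $L\Q_\infty/L$. For every character $\chi$ of $\Gal(L'/\Q)$,
\[ \sum_g\chi(g)\exp^*(gz)=\frac{L_{\Sigma_L}(f,\chi,r)}{\Omega}\,\omega_f. \]
\item If $L_1\subset L$, then the corestriction of $\mathbf z_L$ is
\[ \prod_{\ell\in\Sigma_L\smallsetminus\Sigma_{L_1}}\bigl(1-a_\ell(f)\ell^{-r}\Fr_\ell^{-1}+\ell^{-1}\Fr_\ell^{-2}\bigr)\cdot\mathbf z_{L_1}. \]
\end{enumerate}
\end{theorem}

\begin{proof}
Theorems 12.4 and 12.5 of \cite{Kato}, applied to the twists of $f$ by the characters of $\Delta_L$, give the first sentence and classes $\mathbf z_L\in\mathbf H^1_L[1/p]$ satisfying (1). Property (1) characterizes them, by Rohrlich's non-vanishing theorem, and this gives (2).

It remains to bound the denominators. Take the integral Euler system of \cite[Example 13.3]{Kato} attached to a symbol $a(A)$ and to $j=k-1$, chosen as in \cite[Lemma 13.11]{Kato} so that its Betti class has non-zero component of the relevant sign. Take Kato's two auxiliary integers congruent to $1$ modulo $A$, and add their prime factors to $S$. By \cite[Theorems 6.6 and 9.7]{Kato}, after multiplication by the Euler factors at $S$ this system equals $(\xi\mathbf z_L)_L$ for some non-zero $\xi\in\Lambda[1/p]$. The element $\xi$ is independent of $L$ because the primes of $S$ split in $L$. Thus $p^a\xi_0\mathbf z_L\in\mathbf H^1_L$ for a fixed $a$ and a fixed distinguished polynomial $\xi_0$.

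The image of this class in $\mathbf H^1_L/\xi_0\subset H^1(L,T^*\otimes\Lambda/\xi_0)$ is $p$-power torsion. So it is killed by the order $p^b$ of $H^0(L,A^*\otimes\Lambda/\xi_0)$. This finite group is independent of $L$, since $L$ is unramified at $S$ and the module is unramified outside $S$. As $\mathbf H^1_L$ is $\Lambda$-torsion-free, we may take $c=a+b$.
\end{proof}

We fix $S$ so large that the theorem applies to $f$ and to $f^K$. Let $\lambda_\p$ generate the fractional ideal
\[ p^{-c}\cdot\Char_\Lambda\bigl(\mathbf H^1_\Q/\Lambda p^c\mathbf z_\Q\bigr)\cdot\Char_\Lambda\bigl(\mathbf H^2_\Q\bigr)^{-1}. \]
It does not depend on $S$: adding a prime multiplies both characteristic ideals by its Euler factor. By \emph{Kato's main conjecture for $V$} we mean the assertion $\lambda_\p\in\Lambda^\times$. For odd $p$ this is \cite[Conjecture 12.10]{Kato} on the component of the Iwasawa algebra of $\Q(\mu_{p^\infty})$ that contains the central twist. For $p=2$, Kato leaves out the prime ideal $(\varpi)$ of $\Lambda$; we include it, with the normalization above.

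\section{Tame heights} \label{sec-heights}

\subsection{Auxiliary primes}

Let $K_\sharp=K(\mu_{p^\infty},q^{1/p^\infty}:q\in S)$. An element $\sigma\in G_S$ is \emph{admissible} if it fixes $K_\sharp$ and its eigenvalues on $V$ are different from $\pm1$. These eigenvalues are then distinct and inverse to each other. We put
\[ \EE_\sigma=\det(1-\sigma\,|\,V)\neq0. \]
Let $G^\circ\subset G_S$ be the subgroup acting trivially on $K_\sharp$ and on $V$. Put $\HH=H^1(G_S,V)$.

\begin{lemma} \label{image-lemma}
\begin{enumerate}
\item Admissible elements exist.
\item If $a_1,\dots,a_d$ is a basis of $\HH$, then the vectors $(a_i(g))_i$, for $g\in G^\circ$, span $V^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
The image of $G_\Q$ in $\mathrm{GL}(V)$ contains an infinite group of scalars, and the Zariski closure of the image of $G_{\Q(\mu_{p^\infty})}$ contains a maximal torus of $\SL(V)$. This follows from the open image theorem (see \cite{Ribet}), or from class field theory if $f$ has complex multiplication. The group $\Gal(K_\sharp/K(\mu_{p^\infty}))$ embeds equivariantly in $\Z_p(1)^S$, whereas $\End(V)$ has weight $0$. Hence $K_\sharp\cap K(V)$ is finite over $K(\mu_{p^\infty})$, and (1) follows.

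The group $\Gal(K(V)/\Q)$ has a central element acting on $V$ by a scalar $\neq1$, so its cohomology with values in $V$ vanishes. There is no non-zero equivariant homomorphism from a submodule of $\Z_p(1)^S$ to $V$. Therefore restriction to $G^\circ$ is injective on $\HH$. The span in (2) is a subrepresentation of $V^d$. If it were proper, absolute irreducibility would give a non-trivial linear combination of the $a_i$ vanishing on $G^\circ$.
\end{proof}

Let $\sigma$ be admissible. By Chebotarev's theorem there are primes $\ell_n\to\infty$ with Frobenius elements $\Fr_{\ell_n}\to\sigma$ in $G_S$, such that $\ell_n$ splits completely in $K(\mu_{2p^n},q^{1/p^n}:q\in S)$. Choose a surjection
\[ \psi_n:(\Z/\ell_n\Z)^\times\longrightarrow\Z/p^n\Z \]
and view it also as a character of $G_\Q$. Then
\begin{equation} \label{psi-trivial}
\text{$\psi_n$ vanishes on the decomposition groups at $S\cup\{\infty\}$.}
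\end{equation}
Fix a basis of $\Z_p(1)$. Multiplying $\psi_n$ by a unit, we may assume that
\begin{equation} \label{psi-norm}
\inv_{\ell_n}(\psi_n\cup\eta)=\eta(\Fr_{\ell_n})\quad\text{for all unramified $\eta\in H^1(\Q_{\ell_n},\mu_{p^n})$.}
\end{equation}

\subsection{The pairing modulo $p^n$} \label{pairing-subsec}

Write $\ell=\ell_n$ and $\psi=\psi_n$, put $\Sigma=S\cup\{\ell\}$, and let $L$ be a number field. Compactly supported cohomology is taken with Tate cohomology at the real places. A class in $H^2_c(G_{L,\Sigma},\cdot)$ is given by a $2$-cocycle together with local trivializations $\varepsilon_v$ at the places above $\Sigma\cup\{\infty\}$.

Let $a\in H^1(G_{L,S},T^*)$ be locally trivial above $\ell$. Represent it by a cocycle; for $v\,|\,\ell$ there is a unique $u_v\in T^*$ with $a=du_v$ on $G_{L_v}$. Define
\[ \beta_\psi(a)\in H^2_c(G_{L,\Sigma},T^*/p^n) \]
by the cocycle $\psi\cup a$, with $\varepsilon_v=-\psi\cup u_v$ for $v\,|\,\ell$ and $\varepsilon_v=0$ for the other $v$. By \eqref{psi-trivial} this makes sense and does not depend on the cocycle. For $b\in H^1(G_{L,S},T)$ let
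\[ h_{\psi,L}(a,b)\in\cO/p^n \]
be the Poitou--Tate pairing of $\beta_\psi(a)$ and $b$. Since $\beta_\psi$ commutes with restriction, for a finite extension $L'/L$ we have
\begin{equation} \label{projection}
h_{\psi,L'}(\res a,b)=h_{\psi,L}(a,\cores b).
\end{equation}

Suppose that $a\cup b=dw$ for a cochain $w:G_{L,\Sigma'}\to\cO(1)$, where $\Sigma'\supset\Sigma$ is finite. For $v$ not above $S$, the restriction of $w$ to the inertia group is a multiple of the tame character with values in $\Z_p(1)$. Let $\ord_v(w)\in\cO$ be the multiplier.

\begin{lemma} \label{local-lemma}
One has $h_{\psi,L}(a,b)=\sum_vh_v$, the sum being over the finite places not above $S$, where
\begin{enumerate}
\item $h_v=\inv_v\bigl(\psi\cup(w-u_v\cup b)\bigr)$ if $v\,|\,\ell$;
\item $h_v=\pm\psi(\Fr_v)\ord_v(w)$, with a universal sign, whenever $\psi|_{G_L}$ is unramified at $v$ (also if $v\,|\,\ell$).
\end{enumerate}
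\end{lemma}

\begin{proof}
For $v$ not above $\Sigma$, choose an unramified cochain $\varepsilon_v$ with $d\varepsilon_v=\psi\cup a$. We have $\psi\cup a\cup b=-d(\psi\cup w)$. So the cochain description of the Poitou--Tate pairing (\cite[Ch. I, \S4]{Milne}, \cite[Ch. 5]{Nek06}) gives
\[ h_{\psi,L}(a,b)=\sum_v\inv_v(\psi\cup w+\varepsilon_v\cup b). \]
The terms above $S\cup\{\infty\}$ vanish by \eqref{psi-trivial}, and (1) is clear. In case (2), $\varepsilon_v$ is unramified, and $a\cup b=dw_0$ on $G_{L_v}$ for an unramified cochain $w_0$. The cocycle $\psi\cup w_0+\varepsilon_v\cup b$ is unramified, so its invariant is zero. The cocycle $w-w_0$ is a Kummer class of valuation $\ord_v(w)$, and (2) follows from local class field theory.
\end{proof}

\subsection{The limit pairing}

Let $a,b\in\HH$. The group of unramified classes in $H^1(\Q_{\ell_n},T^*)$ is killed by $\det(1-\Fr_{\ell_n})$, which tends to $\EE_\sigma\neq0$. So for a fixed large $c$ the element $h_{\psi_n,\Q}(p^ca,p^cb)$ is defined for all large $n$.

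The class $a\cup b\in H^2(G_S,F_\p(1))$ has trivial invariants away from $p$ by \eqref{purity}. By the reciprocity law it is zero. Choose $w:G_S\to F_\p(1)$ with $dw=a\cup b$.

\begin{proposition} \label{limit-prop}
The sequence $p^{-2c}h_{\psi_n,\Q}(p^ca,p^cb)$ converges to
\[ h_\sigma(a,b)=w(\sigma)-\bigl\langle(\sigma-1)^{-1}a(\sigma),b(\sigma)\bigr\rangle. \]
In particular, $h_\sigma$ is a well-defined bilinear form on $\HH$.
\end{proposition}

\begin{proof}
As $w$ is unramified outside $S$, only $v=\ell_n$ contributes in Lemma \ref{local-lemma}. By \eqref{psi-norm}, its contribution is the displayed expression with $\Fr_{\ell_n}$ in place of $\sigma$.
\end{proof}

\begin{proposition} \label{span-prop}
The span of the forms $h_\sigma$, for admissible $\sigma$, contains every symmetric bilinear form on $\HH$.
\end{proposition}

\begin{proof}
Let $(a_i)$ be a basis of $\HH$ and suppose that $\sum c_{ij}h_\sigma(a_i,a_j)=0$ for all admissible $\sigma$. We must show that $c_{ij}+c_{ji}=0$.

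Fix an admissible $\sigma$, put $J=(\sigma-1)^{-1}$, and use cocycles that vanish at $\sigma$. For $g\in G^\circ$ the element $g\sigma$ is admissible and
\[ h_{g\sigma}(a,b)=w(\sigma)+w(g)-\langle Ja(g),b(g)\rangle. \]
For $g,g'\in G^\circ$ we have $w(gg')=w(g)+w(g')-\langle a(g),b(g')\rangle$. Moreover $1+J=\sigma J$, and the adjoint of $J$ is $-\sigma J$. Hence
\[ (h_{gg'\sigma}-h_{g\sigma}-h_{g'\sigma}+h_\sigma)(a,b)=-\langle\sigma Ja(g),b(g')\rangle-\langle\sigma Jb(g),a(g')\rangle. \]
It follows that $\sum(c_{ij}+c_{ji})\langle\sigma Ja_i(g),a_j(g')\rangle=0$ for all $g,g'\in G^\circ$. Since $\sigma J$ is invertible, part (2) of Lemma \ref{image-lemma} finishes the proof.
\end{proof}

\section{The tame Gross--Zagier formula} \label{sec-GZ}

Fix an admissible $\sigma$ and a sequence $(\ell_n,\psi_n)$ as above. We take $n$ large and often drop it from the notation. Let $\alpha,\beta$ be the eigenvalues of $\Fr_\ell$ on $V$. Then $\alpha+\beta=\ell^{1-r}a_\ell(f)$ and $\alpha\beta=\ell$, and as complex numbers $\bar\alpha=\beta$. We order them so that they converge $p$-adically to the eigenvalues of $\sigma$.

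\subsection{Mazur--Tate elements} \label{MT-subsec}

Let $L_n$ be the field cut out by $\psi_n$ and $\Delta_n$ its Galois group. Define $\theta_n\in\bar\Q_p[\Delta_n]$ by
\[ \chi(\theta_n)=L_{S\cup\{\ell\}}(f,\bar\chi,r)/\Omega\qquad\text{for all characters $\chi$ of $\Delta_n$.} \]
The prime $p$ splits completely in $L_n$. So, by Theorem \ref{kato-thm}, $\theta_n\omega_f$ is the image of $\mathbf z_{L_n}$ modulo $t_0$ under $\exp^*\otimes1$ on $H^1_s[1/p]\otimes\cO[\Delta_n]$. In particular the coefficients of $\theta_n$ are bounded. Define $\theta_n^K$ and $\Omega^K$ in the same way for $f^K$.

For an element of $\bar\Q_p[\Delta_n]$ with bounded coefficients put
\[ \partial\Bigl(\sum x_g[g]\Bigr)=\sum x_g\psi_n(g). \]
This is a derivation with respect to the augmentation. By \eqref{psi-trivial}, every character $\chi$ of $\Delta_n$ satisfies $\chi(-1)=1$ and $\chi(q)=1$ for $q\in S$. We use this, and $\epsilon(\ell)=1$, without further comment.

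\subsection{The analytic kernel}

\subsubsection{Eisenstein series of weight $1$}

Let $\eta_1,\eta_2$ be primitive characters of conductors $q_1,q_2$ with $\eta_1\eta_2$ odd. Let $E(\eta_1,\eta_2)$ be the Eisenstein series of weight $1$ whose $m$-th coefficient is $(\eta_1*\eta_2)(m)$ for $m\geq1$. With Hecke summation (\cite[\S7.2]{Miyake}),
\begin{equation} \label{lattice-sum}
G(\eta_1,\eta_2)(z):=\frac12\sum_{(c,d)\neq(0,0)}\frac{\eta_1(c)\bar\eta_2(d)}{cq_2z+d}=\frac{-2\pi i\,\tau(\bar\eta_2)}{q_2}\,E(\eta_1,\eta_2)(z).
\end{equation}
Write $q_i=Q_iR_i$ with $Q=Q_1Q_2$ prime to $R_1R_2$, and factor $\eta_i=\eta_{i,Q}\eta_{i,R}$ accordingly. Let $R$ be a multiple of $R_1R_2$ prime to $Q$. Let $W_Q=\bigl(\begin{smallmatrix}Qx_1&x_2\\QRx_3&Qx_4\end{smallmatrix}\bigr)$ have determinant $Q$, with $x_1\equiv1\pmod R$ and $x_2\equiv1\pmod Q$. We normalize the slash operator so that positive scalars act trivially. The unimodular substitution
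\[ (c,d)\longmapsto(cQ_2x_1+dx_3R/R_2,\ cR_2x_2+dQ_1x_4) \]
in \eqref{lattice-sum} gives the Atkin--Lehner formula
\begin{equation} \label{AL}
E(\eta_1,\eta_2)\big|W_Q=\frac{\tau(\eta_{1,Q})\,\tau(\eta_{2,Q})}{\sqrt Q\;\eta_{1,R}(Q_2)\,\eta_{2,R}(Q_1)}\,E\bigl(\eta_{1,R}\bar\eta_{2,Q},\,\eta_{2,R}\bar\eta_{1,Q}\bigr).
\end{equation}
For $N$ prime to $Q$, the operator $W_Q$ commutes with $z\mapsto Nz$ up to the factor $(\eta_{1,Q}\eta_{2,Q})(N)^{\pm1}$.

For two forms of weight $1$, their Rankin--Cohen bracket of order $r-1$ is the cusp form of weight $k$
\[ [g,g']=\sum_{a+b>0}a_a(g)\,a_b(g')\,(a+b)^{r-1}P_{r-1}\Bigl(\frac{a-b}{a+b}\Bigr)q^{a+b}. \]
It commutes with the slash operators. For a character $\chi$ of $\Delta_n$ with $\chi^2\neq1$ put
\[ \tilde\Phi_\chi=\bigl[E(\chi,\epsilon\chi)(z),\,E(\bar\chi^2,\epsilon)(Nz)\bigr]\in S_k\bigl(\Gamma_0(N\delta\ell^2)\bigr), \]
and let $\Phi_\chi$ be its trace to level $N\ell^2$.

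\subsubsection{Fourier coefficients}

\begin{lemma} \label{fourier-lemma}
If $\ell\,|\,m$, then $\displaystyle a_m(\Phi_\chi)=-m^{r-1}\sum_{\ell\nmid\nu,\ d|\nu}\rho_m(\nu,d)\,\chi(\nu/d^2)$.
\end{lemma}

\begin{proof}
As $\delta$ is square-free, the trace is $\sum_{\delta=\delta_1\delta_2}\delta_1^{1-r}\,\tilde\Phi_\chi|W_{\delta_1}|U_{\delta_1}$. By \eqref{AL} and $\tau(\epsilon_1)^2=\epsilon_1(-1)\delta_1$,
\[ \tilde\Phi_\chi|W_{\delta_1}=\epsilon_1(-N)\bigl[E(\epsilon_1\chi,\epsilon_2\chi)(z),\,E(\epsilon_1\bar\chi^2,\epsilon_2)(Nz)\bigr]. \]
So $m^{1-r}a_m(\Phi_\chi)$ is the sum, over $\delta_1$ and over the solutions of $a+Nb_1b_2=m\delta_1$, of
\[ \epsilon_1(-Nb_1)\,\epsilon_2(b_2)\,(\epsilon_1*\epsilon_2)(a)\,P_{r-1}\Bigl(1-\frac{2Nb_1b_2}{m\delta_1}\Bigr)\,\chi(a)\bar\chi^2(b_1). \]
Only $a$ prime to $\ell$ contributes. Hence constant terms do not intervene, and $\chi(a)=\chi(b_1b_2)$. Put $\nu=\delta_2b_1b_2$ and $d=\delta_2b_1$. The lemma follows from $(\epsilon_1*\epsilon_2)(\delta_2a)=\epsilon_1(\delta_2)(\epsilon_1*\epsilon_2)(a)$ and $\epsilon_1(-N)=-\epsilon_2(-N)$.
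\end{proof}

\subsubsection{The $f$-component}

Put $U=\ell^{1-r}U_\ell$. For a form $g$ put $a_\Pi(g)=\sum_mc_ma_m(g)=a_1(\Pi g)$.

\begin{proposition} \label{rankin-prop}
One has
\[ a_\Pi\bigl((U^2-1)(U-\beta)U\Phi_\chi\bigr)=\alpha^2\,\tau(\chi)^2\,\frac{L(f,\bar\chi,r)\,L(f^K,\bar\chi,r)}{\Xi}. \]
\end{proposition}

\begin{proof}
Let $f_\alpha=f-\alpha^{-1}f|W_\ell$ and $f_\beta=f-\beta^{-1}f|W_\ell$; their $U$-eigenvalues are $\alpha$ and $\beta$. We have $(f,f)_{N\ell}=(\ell+1)(f,f)_N$ and $(f,f|W_\ell)_{N\ell}=(\alpha+\beta)(f,f)_N$. Therefore
\[ (f_\beta,f_\beta|W_\ell)_{N\ell}=0,\qquad(f_\alpha,f_\beta|W_\ell)_{N\ell}=(\alpha-\beta)(1-\alpha^{-2})(f,f)_N. \]
On $S_k(\Gamma_0(N\ell))$, the operator $U^2-1$ kills the $\ell$-new forms, and $\Pi$ projects the $\ell$-old forms onto the span of $f_\alpha$ and $f_\beta$. So for every $g$ of level $N\ell$,
\begin{equation} \label{extract}
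a_\Pi\bigl((U^2-1)(U-\beta)g\bigr)=\alpha^2\,(g,f_\beta|W_\ell)_{N\ell}\big/(f,f)_N.
\end{equation}
We take $g=U\Phi_\chi$ and put $M=N\delta\ell^2$. By adjunction,
\[ (U\Phi_\chi,f_\beta|W_\ell)_{N\ell}=(\Phi_\chi,f_\beta|W_{\ell^2})_{N\ell^2}=(\tilde\Phi_\chi|W_{\ell^2},f_\beta)_M. \]
Put $g_1=E(\bar\chi,\epsilon\bar\chi)$ and $G=G(1,\epsilon\chi^2)$. From \eqref{AL}, \eqref{lattice-sum} and $\tau(\epsilon\bar\chi^2)=i\sqrt\delta\,\tau(\bar\chi^2)$ we get
\[ \tilde\Phi_\chi|W_{\ell^2}=\frac{\tau(\chi)^2\tau(\bar\chi^2)}{\ell}\bigl[g_1,E(1,\epsilon\chi^2)(N\ell z)\bigr]=\frac{\sqrt\delta\,\tau(\chi)^2}{2\pi}\bigl[g_1,G(N\ell z)\bigr]. \]
For $e\,|\,N$ with $e>1$, the form $[g_1,G(N\ell z/e)]$ has level $M/e$ and is orthogonal to $f_\beta$. By M\"obius inversion we may thus replace $G(N\ell z)$ with the part of its lattice sum in which $d$ is prime to $N$. That part is $L_{\{q|N\}}(1,\epsilon\bar\chi^2)E^*$, where $E^*$ is the Eisenstein series obtained by summing over $\Gamma_\infty\backslash\Gamma_0(M)$.

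Let $D$ be the Maass--Shimura operator. The bracket $[g_1,E^*]$ is $(-1)^{r-1}\binom{k-2}{r-1}$ times the holomorphic projection of $g_1D^{r-1}E^*$. The Rankin--Selberg method (\cite[Theorem 2]{Shimura76}) now gives
\[ \bigl([g_1,E^*],f_\beta\bigr)_M=\frac{(k-2)!}{(4\pi)^{k-1}}\sum_{m\geq1}\frac{a_m(g_1)a_m(f)}{m^s}\bigg|_{s=r}; \]
here we used that $a_m(g_1)=0$ for $\ell\,|\,m$. The product of the last value and $L_{\{q|N\}}(1,\epsilon\bar\chi^2)$ is $L(f,\bar\chi,r)L(f^K,\bar\chi,r)$. Since $2\pi(4\pi)^{k-1}=2^{2k-1}\pi^k$, the proposition follows from \eqref{extract}.
\end{proof}

Extend $\psi$ to $\Q^\times$ by $\psi(\ell)=0$, and for $0\leq j\leq4$ put
\[ \mathsf c_j=\sum_mc_m\,m^{r-1}\sum_{\ell\nmid\nu,\ d|\nu}\rho_{m\ell^j}(\nu,d)\,\psi(\nu/d^2). \]
The coefficients are $p$-adically bounded, since $m$ runs over a fixed finite set and $\ell$ is a unit. Put $\EE_S=L'_S(f,r)/L'(f,r)$, the product of the reciprocal Euler factors at $S$.

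\begin{proposition} \label{analytic-prop}
One has
\[ \mathsf c_4-\beta\mathsf c_3-\mathsf c_2+\beta\mathsf c_1\approx-\alpha^2\,\EE_\sigma\,\frac{\Omega\,L(f^K,r)}{\Xi\,\EE_S}\,\partial\theta_n. \]
\end{proposition}

\begin{proof}
By Lemma \ref{fourier-lemma}, the left side of Proposition \ref{rankin-prop} is $\chi(\mathcal K_n)$ for an element $\mathcal K_n\in\bar\Q_p[\Delta_n]$ with bounded coefficients, and $\partial\mathcal K_n=-(\mathsf c_4-\beta\mathsf c_3-\mathsf c_2+\beta\mathsf c_1)$. The right side is $\chi(\Theta_n)$, where
\[ \Theta_n=\frac{\alpha^2\,\Omega\,\Omega^K}{\Xi\,\EE_S}\cdot\frac{L(f^K,r)}{L_S(f^K,r)}\cdot\mathfrak g_n^2\,\theta_n\,\theta_n^K \]
and $\mathfrak g_n$ is the image of $\sum_{a=1}^{\ell-1}e^{2\pi ia/\ell}[a]$.

The difference $\mathcal K_n-\Theta_n$ has bounded coefficients and is killed by every $\chi$ with $\chi^2\neq1$. So its coefficients are constant on the cosets of $\Delta_n^2$. Twice the sum of $\psi_n$ over such a coset is $0$. Hence $\partial\mathcal K_n\approx\partial\Theta_n$.

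The augmentations of $\mathfrak g_n$, $\theta_n$ and $\theta_n^K$ are $-1$, $0$ and $(1-\alpha/\ell)(1-\beta/\ell)L_S(f^K,r)/\Omega^K$. As $(1-\alpha/\ell)(1-\beta/\ell)\to\EE_\sigma$, the Leibniz rule gives the result.
\end{proof}

\subsection{The geometric kernel}

For $0\leq j\leq4$ the cycles $Z$ and $\Pi Z_{\ell^j}$ have disjoint supports, because $m\ell^i$ is never a norm from $K$ when $c_m\neq0$. Put
\[ \mathsf h_j=\kappa^{-1}\sum_{q\notin S\cup\{\ell\}}\psi(q)\,i_q(Z,\Pi Z_{\ell^j}). \]

\begin{lemma} \label{compare-lemma}
Modulo $x^5$ one has $(1-x)\sum_j\mathsf h_jx^j\approx(1+x)\sum_j\mathsf c_jx^j$.
\end{lemma}

\begin{proof}
Recall that $\psi$ vanishes at $\ell$ and on $S$. By \eqref{hecke-rel} and part (2) of Theorem \ref{zhang-thm}, the coefficient of $x^j$ in $(1-x)^{-2}\sum\mathsf h_ix^i$ is
\[ \sum_mc_m\,m^{r-1}\sum_{\nu,d}\rho_{m\ell^j}(\nu,d)\,\psi(\nu/d^2), \]
with no restriction on $\nu$. Write $\nu=\ell^i\nu_0$ and $d=\ell^{i'}d_0$ with $\nu_0,d_0$ prime to $\ell$. Since $\ell>m\delta$, we have $i\leq j$, and $m\ell^{j-i}\delta-N\nu_0$ is prime to $\ell$. As $\epsilon_1(\ell)=\epsilon_2(\ell)$, definition \eqref{rho-def} gives
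\[ \rho_{m\ell^j}(\nu,d)=(i+1)\,\rho_{m\ell^{j-i}}(\nu_0,d_0). \]
There are $i+1$ values of $i'$. So the coefficient equals $\sum_{i\leq j}(i+1)^2\mathsf c_{j-i}$. Finally, $\sum_i(i+1)^2x^i=(1+x)/(1-x)^3$.
\end{proof}

Define $\mathsf u_j\in\cO$ by
\begin{equation} \label{u-def}
\sum_j\mathsf u_jx^j=\frac{(1-x)^2}{(1-\alpha x)(1-\beta x)}.
\end{equation}
By \eqref{hecke-rel}, the Abel--Jacobi class of $\Pi Z_{\ell^j}$ is $\mathsf u_jy$.

\begin{proposition} \label{geometric-prop}
For $1\leq j\leq4$ one has $\kappa\,\mathsf h_j\approx\pm2\,\mathsf u_j\,h_\sigma(y,y)$, with a sign independent of $j$ and $n$.
\end{proposition}

\begin{proof}
We work over $L=K_{\ell^j}$ with the cycles $Z$ and $Y=\Pi Y_{\ell^j}$, whose denominators are bounded. Let $H$ be $H^{k-1}(X_{\bar\Q},\cO(r))$ modulo torsion.

The cohomology of the complement of one support relative to the other has a subquotient with graded pieces $F_\p(1)$, $H[1/p]$, $F_\p$. This mixed extension is described by cocycles $a,b$, representing the Abel--Jacobi classes of $Z$ and $Y$, and a cochain $w$ with $dw=a\cup b$. At the places $v$ not above $S$ it computes the intersection multiplicities:
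\begin{equation} \label{ord-int}
\ord_v(w)=\pm i_v(Z,Y),
\end{equation}
with a universal sign (\cite[\S2]{Beilinson}, \cite[Ch. II, \S\S1--2]{Nek95}). The construction can be made with coefficients in $\cO$ once the cycles are multiplied by an integer that clears their denominators and kills the torsion in the cohomology of $X_{\bar\Q}$. So the values of $a$, $b$, $w$ are bounded.

The torsion of $H^1(L,H)$ is $H^0(L,H\otimes F_\p/\cO)$. This finite group does not depend on $\ell$, because $L/K_1$ is totally ramified above $\ell$, where $H$ is unramified. The class of $b$ lies in $H^1(L,V)$. Hence we can change $b$ by the coboundary of a bounded vector, and $w$ accordingly, so that $b$ takes values in $V$. We may then replace $a$ with its orthogonal projection to $V$. This does not affect \eqref{ord-int}. Now $a$ represents $\res y$, and $\cores_{L/\Q}b$ represents $2\mathsf u_jy$. After multiplication by a fixed power $p^c$, these identities hold integrally. By \eqref{projection} and Proposition \ref{limit-prop},
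\[ p^{-2c}h_{\psi,L}(p^ca,p^cb)\approx2\,\mathsf u_j\,h_\sigma(y,y). \]

We evaluate the left side by Lemma \ref{local-lemma}. As $j\geq1$ and $\cO_K^\times=\{\pm1\}$, the ramification index of $L$ above $\ell$ is divisible by $\ell-1$. So $\psi|_{G_L}$ is unramified everywhere, and the left side is $\pm\sum_v\psi(\Fr_v)\,i_v(Z,Y)$.

Let $v\,|\,\ell$. Since $\ell$ splits in $K$, elliptic curves with complex multiplication by $\cO_K$ have ordinary reduction at $v$, and the degree of an isogeny between two such reductions is the norm of an ideal of $K$. Hence $Z$ and $Y$ have disjoint reductions and $i_v(Z,Y)=0$. For $v\,|\,q\neq\ell$ we have $\psi(\Fr_v)=f_v\psi(q)$, and the projection formula gives $\sum_{v|q}f_v\,i_v(Z,Y)=i_q(Z,\Pi Z_{\ell^j})$. The total is $\pm\kappa\,\mathsf h_j$.
\end{proof}

\subsection{Proof of Theorem D}

Multiply the identity of Lemma \ref{compare-lemma} by $(1-x)(1-\beta x)$ and take the coefficient of $x^4$. Only the indices $1\leq j\leq4$ occur. On the right we get $\mathsf c_4-\beta\mathsf c_3-\mathsf c_2+\beta\mathsf c_1$. By \eqref{u-def},
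\[ (1-x)^2(1-\beta x)\sum_j\mathsf u_jx^j=\frac{(1-x)^4}{1-\alpha x}, \]
and the coefficient of $x^4$ in this series is $(\alpha-1)^4$. Propositions \ref{analytic-prop} and \ref{geometric-prop} therefore give
\[ \alpha^2\,\EE_\sigma\,\frac{\Omega\,L(f^K,r)}{\Xi\,\EE_S}\,\partial\theta_n\approx\pm\frac2\kappa\,(\alpha-1)^4\,h_\sigma(y,y). \]
Now $(\alpha-1)^4/\alpha^2\to\EE_\sigma^2$. Part (1) of Theorem \ref{zhang-thm} says that
\[ \LL=\pm\frac{2\,\Xi\,\EE_S}{\kappa\,\Omega\,L(f^K,r)}. \]
Thus $\partial\theta_n\to\pm\EE_\sigma\,\LL\,h_\sigma(y,y)$. \qed

\section{The $\p$-part of the TNC for $\MM$} \label{sec-proof}

By Proposition \ref{span-prop} we can choose admissible elements $\sigma_1,\dots,\sigma_s$ such that the span of the $h_{\sigma_i}$ contains all symmetric forms on $\HH$. The element $\sigma_1$ may be prescribed in advance. Choose sequences $(\ell_{i,n},\psi_{i,n})$ for the $\sigma_i$, with distinct primes, and put $\EE=\prod_i\EE_{\sigma_i}$.

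\subsection{Passing to the limit} \label{patch-subsec}

Put
\[ R=\Lambda[[t_1,\dots,t_s]],\qquad\mathfrak a=(t_1,\dots,t_s),\qquad\fP=(t_0,\mathfrak a),\qquad R_n=R\big/\bigl((1+t_i)^{p^n}-1\bigr)_{1\leq i\leq s}. \]
Let $L_{(n)}$ be the field cut out by $\psi_{1,n},\dots,\psi_{s,n}$. These characters identify $\Lambda[\Delta_{L_{(n)}}]$ with $R_n$. Put $\Sigma_n=\Sigma_{L_{(n)}}$ and
\[ C_0=\tau_{\leq2}\RG(G_S,T^*\otimes\Lambda),\qquad C_n=\tau_{\leq2}\RG(G_{\Sigma_n},T^*\otimes R_n). \]
These complexes are perfect, and their formation commutes with setting any of the variables $t_i$ equal to $0$. For odd $p$ the truncation does nothing and this is standard (\cite[Ch. 4]{Nek06}). For $p=2$, the fibre of the restriction map to $\RG(\R,T^*)\otimes_\cO R_n$ has these properties, and $C_n$ is an extension of $\tau_{\leq2}\RG(\R,T^*)\otimes_\cO R_n$ by that fibre.

For each $n$ we have the following data.
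\begin{enumerate}
\item The class $p^c\mathbf z_{L_{(n)}}\in H^1(C_n)$.
\item The inflation map $\iota_n:C_0\to C_n/\mathfrak a$. Its cone is the sum, over $\ell=\ell_{1,n},\dots,\ell_{s,n}$, of the complexes $T^*\otimes\Lambda\xrightarrow{1-\ell^{-1}\Fr_\ell}T^*\otimes\Lambda$ in degrees $1$ and $2$.
\item A morphism $\phi_n:C_n/t_0\to(R_n/t_0)[-1]$, defined as follows. Since $\cO$ is a discrete valuation ring, we can fix a morphism $\RG(\Q_p,T^*)\to\cO[-1]$ inducing the projection onto $H^1_s\simeq\cO$. The group $G_{\Q_p}$ acts trivially on $R_n/t_0$. So we may tensor this morphism with $R_n/t_0$ and compose with localization at $p$. Define $\phi_0:C_0/t_0\to\cO[-1]$ in the same way.
\end{enumerate}

By (2), the minimal free models of the $C_n$ have bounded ranks. Represent their differentials, the data above and the homotopies expressing the relations among them by matrices, and lift the entries to $R$. The ring $R$ is compact and the kernels of $R\to R_n$ tend to $0$. After passing to a subsequence, the sizes are constant and all the matrices converge.

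In the limit we obtain a perfect complex $C$ over $R$, a class $\mathbf z\in H^1(C)[1/p]$, and morphisms $\iota:C_0\to C/\mathfrak a$ and $\phi:C/t_0\to(R/t_0)[-1]$, with $\phi\iota=\phi_0$ modulo $\fP$. Since the $\sigma_i$ act trivially on $\mu_{p^\infty}$,
\begin{equation} \label{cone}
\mathrm{Cone}(\iota)\simeq\bigoplus_i\bigl[T^*\otimes\Lambda\xrightarrow{1-\sigma_i}T^*\otimes\Lambda\bigr],\qquad\mathbf z\equiv\EE\cdot\iota(\mathbf z_\Q)\pmod{\mathfrak a}.
\end{equation}
The congruence is the limit of part (2) of Theorem \ref{kato-thm}. In particular, $\iota$ is a quasi-isomorphism after inverting $p$.

\subsection{Regularity at the origin}

The ring $R_\fP$ is regular local with residue field $F_\p$, and $C\otimes_RF_\p\simeq\RG(G_S,V)$. Let $e=\dim H^2(G_S,V)$; then $\dim\HH=e+1$ by the Euler characteristic formula. Hence
\[ C_\fP\simeq\bigl[R_\fP^{e+1}\xrightarrow{\ \mathsf A\ }R_\fP^e\bigr] \]
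in degrees $1$ and $2$, where the entries of $\mathsf A$ lie in $\fP R_\fP$. The signed maximal minors of $\mathsf A$ define a canonical map $\Det^{-1}(C_\fP)\to H^1(C_\fP)$, compatible with base change. Let $\mathbf b$ be the image of an $R$-basis of $\Det^{-1}(C)$.

\begin{proposition} \label{regular-prop}
One has $\mathbf z=\lambda\mathbf b$ with $\lambda\in R_\fP$, and $\lambda\equiv\lambda_\p\pmod{\mathfrak a}$ up to a unit of $\Lambda$. In particular, $\lambda_\p$ has no pole at $t_0=0$.
\end{proposition}

\begin{proof}
We first identify the linear part of $\mathsf A$ modulo $t_0$. The coefficient of $t_i$ is a Bockstein map $\HH\to H^2(G_S,V)$. Let $a\in\HH$, multiplied by a fixed large power of $p$. At level $n$ and modulo $p^n$, the Bockstein map sends $\iota_n(a)$ to $\pm\psi_{i,n}\cup a$. This class is obtained by applying $\iota_n$ to the image of $\pm\beta_{\psi_{i,n}}(a)$ under
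\[ H^2_c(G_{S\cup\{\ell_{i,n}\}},T^*/p^n)\longrightarrow H^2_c(G_S,T^*/p^n)\longrightarrow H^2(G_S,T^*/p^n). \]
The first arrow is dual to inflation. By Proposition \ref{limit-prop}, the limit Bockstein map is therefore
\begin{equation} \label{bockstein}
\HH\xrightarrow{\ a\mapsto\pm h_{\sigma_i}(a,\cdot)\ }\HH^*=H^2_c(G_S,V)\longrightarrow H^2(G_S,V).
\end{equation}
By \eqref{purity} the last arrow is surjective. It is thus the restriction of linear forms to an $e$-dimensional subspace of $\HH$. Choose a basis of $\HH$ that begins with a basis of this subspace. Then the linear part $\mathsf A_1$ of $\mathsf A$ modulo $t_0$ consists, up to sign, of the first $e$ rows of the matrix of $\sum_it_ih_{\sigma_i}$.

We claim that the maximal minors of $\mathsf A$ have no common factor in $R_\fP$. This is clear if $e=0$. Otherwise, by the choice of the $\sigma_i$, a linear substitution $t_i=t_i(u,u')$ turns $\sum t_ih_{\sigma_i}$ into the symmetric matrix whose $(i,j)$ entry is $u$ if $i+j=e+1$, is $u'$ if $i+j=e+2$, and is $0$ elsewhere. Two of the maximal minors of $\mathsf A_1$ then become $\pm u^e$ and $\pm u'^e$. So these two minors are non-zero and coprime in $F_\p[t_1,\dots,t_s]$. A common non-unit factor of the minors of $\mathsf A$ would reduce modulo $t_0$ to a power series whose initial form is non-constant and divides both. This proves the claim.

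Since $R_\fP$ is factorial, it follows that $\ker\mathsf A=R_\fP\mathbf b$. Hence $\mathbf z=\lambda\mathbf b$ with $\lambda\in R_\fP$.

Define $\mathbf b_0$ from $C_0$ as $\mathbf b$ was defined from $C$. It is non-zero because $\mathbf H^2_\Q$ is torsion, and the definition of $\lambda_\p$ says that $\mathbf z_\Q=\lambda_\p\mathbf b_0$ up to a unit of $\Lambda$. By the description of the cone in \eqref{cone}, $\mathbf b\equiv\EE\cdot\iota(\mathbf b_0)$ modulo $\mathfrak a$, again up to a unit. Comparison with the congruence in \eqref{cone} finishes the proof.
\end{proof}

\subsection{Restriction to a tame line}

Set $t_0=t_2=\dots=t_s=0$ and write $t=t_1$. Applying $\phi$ to Proposition \ref{regular-prop} gives an identity in $\cO[[t]]_{(t)}$:
\begin{equation} \label{main-identity}
\phi(\mathbf z)=\lambda(t)\cdot\phi(\mathbf b),\qquad\lambda(0)\in\cO^\times\cdot\lambda_\p(0).
\end{equation}

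\begin{lemma} \label{left-lemma}
One has $\phi(\mathbf z)\equiv u\,\varpi^\mu\,\EE\,\LL\,h_{\sigma_1}(y,y)\,t\pmod{t^2}$ with $u\in\cO^\times$.
\end{lemma}

\begin{proof}
Let $\theta_n$ be the Mazur--Tate element at $\ell_{1,n}$. By Theorem \ref{kato-thm} and \eqref{dual-exp}, on our line $\phi_n(\mathbf z_{L_{(n)}})$ is, up to a fixed unit, the product of $\varpi^\mu\theta_n$ and the Euler factors at $\ell_{2,n},\dots,\ell_{s,n}$. The constant terms of these factors tend to $\EE_{\sigma_2},\dots,\EE_{\sigma_s}$. The constant term of $\theta_n$ is $0$ and its linear coefficient is $\partial\theta_n$. Now apply Theorem D.
\end{proof}

\begin{lemma} \label{right-lemma}
Let $\varrho=\dim H^1_f(\Q,V)$.
\begin{enumerate}
\item The element $\phi(\mathbf b)$ is divisible by $t^\varrho$. If $\varrho=0$, its constant term is non-zero.
\item Suppose that $\varrho=1$. Let $x$ and $x^*$ generate the images of $H^1_f(\Q,T)$ and $H^1_f(\Q,T^*)$ in $H^1_f(\Q,V)$. Then, with $B$ as in \eqref{B-def},
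\[ \phi(\mathbf b)\equiv u\,\varpi^B\,\EE\,h_{\sigma_1}(x^*,x)\,t\pmod{t^2},\qquad u\in\cO^\times. \]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tilde C$ be the fibre of $\phi$ over $\cO[[t]]$, and let $\tilde C_0$ be the fibre of $\phi_0$. Over $\cO[[t]]_{(t)}$, the complex $\tilde C$ is given by the square matrix obtained by adding the row $\phi$ to $\mathsf A$. By Laplace expansion, $\phi(\mathbf b)$ is the determinant of this matrix, normalized by a basis of $\Det^{-1}(\tilde C)$.

We have $H^1(\tilde C_0)=H^1_f(\Q,T^*)$, and Poitou--Tate duality gives an exact sequence
\begin{equation} \label{PT}
0\to H^1_f(\Q,A)^\vee\to H^2(\tilde C_0)\to\bigoplus_{v\in S\cup\{\infty\}}H^2(\Q_v,T^*)\to H^0(\Q,A)^\vee\to0.
\end{equation}
Here the first map is induced by $H^1(G_S,A)^\vee=H^2_c(G_S,T^*)\to H^2(\tilde C_0)$. The other cohomology groups of $\tilde C_0$ vanish. By \eqref{cone}, the map $\tilde C_0\to\tilde C/t$ is a quasi-isomorphism after inverting $p$. So the square matrix has corank $\varrho$ at $t=0$, which proves (1).

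Let $\varrho=1$. The linear coefficient of the determinant is the image of a basis of $\Det^{-1}(\tilde C/t)$ under the map
\[ \Det^{-1}(\tilde C/t)[1/p]=H^1_f(\Q,V)\otimes H^1_f(\Q,V)\longrightarrow F_\p \]
defined by the Bockstein homomorphism of $\tilde C$. We claim that this map is $\pm h_{\sigma_1}$.

At level $n$, the fibre of $\phi_n$ is the truncation of a Selmer complex in the sense of \cite{Nek06}. Its local condition at $p$ is the extension of scalars of a fixed complex over $\cO$. A class in degree $1$ at $t=0$ is represented by a global cocycle $a$ together with local data at $p$. Lift all of these constantly in $t$. As $\psi_{1,n}$ vanishes on $G_{\Q_p}$, the differential of the lift modulo $t^2$ has global component $\pm t\,\psi_{1,n}\cup a$ and local components zero. So the Bockstein of the class is the image of $\pm\beta_{\psi_{1,n}}(a)$. Passing to the limit as in \eqref{bockstein} proves the claim.

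It remains to find a basis. The torsion of $H^1_f(\Q,T^*)$ is $H^0(\Q,A^*)$. The module $H^1_f(\Q,A)^\vee$ has torsion $\Sha(A)^\vee$, and its free quotient is dual to $\cO x$. The group $H^2(\Q_v,T^*)$ is dual to $H^1(\Q_v,T)_\tors$. Hence \eqref{PT} shows that $\varpi^Bx^*\otimes x$ is a basis of $\Det^{-1}(\tilde C_0)$. By \eqref{cone}, $\EE\varpi^Bx^*\otimes x$ is a basis of $\Det^{-1}(\tilde C/t)$. This proves (2).
\end{proof}

\subsection{Proof of Theorem A}

By Proposition \ref{span-prop}, for every non-zero $a\in\HH$ there is an admissible $\sigma$ with $h_\sigma(a,a)\neq0$.

Suppose that $y\neq0$, and choose $\sigma_1$ with $h_{\sigma_1}(y,y)\neq0$. By Lemma \ref{left-lemma}, $\phi(\mathbf z)$ has a simple zero at $t=0$. Since $\lambda(t)$ is regular there and $\varrho\geq1$, identity \eqref{main-identity} and part (1) of Lemma \ref{right-lemma} force $\varrho=1$ and $\lambda_\p(0)\neq0$. Up to a unit,
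\[ h_{\sigma_1}(y,y)=\varpi^{i(T)+i(T^*)}h_{\sigma_1}(x^*,x). \]
Comparing the linear terms of \eqref{main-identity}, we find
\[ \mu+\ord_\p(\LL)+i(T)+i(T^*)=\ord_\p\bigl(\lambda_\p(0)\bigr)+B. \]
This is part (2).

Conversely, suppose that $\varrho\leq1$ and $\lambda_\p(0)\neq0$. As $\phi(\mathbf z)$ vanishes at $t=0$, so does $\phi(\mathbf b)$; hence $\varrho=1$. Choose $\sigma_1$ with $h_{\sigma_1}(x,x)\neq0$. Then $\phi(\mathbf b)$ has a simple zero, and so does $\phi(\mathbf z)$. By Lemma \ref{left-lemma}, $y\neq0$. \qed

\subsection{Proof of Theorem B}

The cycle $Z_f$ has non-zero height by Theorem \ref{zhang-thm}, so the injectivity of $\reg_{K,\p}$ gives $y\neq0$. By Theorem A and \eqref{K-Q}, $H^1_f(K,V)=F_\p\,y$, and $\Gal(K/\Q)$ acts trivially on this line. Using injectivity again, we see that $H^1_\mot(K,\MM)=F\cdot Z_f$ and that $Z_f$ is invariant. This proves (1), and $\Reg$ is the height of $Z_f$ over $\Q$.

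The $\p$-TNC is now equality \eqref{TNC}. By Theorem A it holds if and only if $\lambda_\p(0)\in\cO^\times$, and (2) follows. If $\p$ has large image, then $\lambda_\p\in\Lambda$ by \cite[Theorem 12.5, (4)]{Kato}. An element of $\Lambda$ is a unit exactly when its constant term is, and (3) follows. \qed

\subsection{Proof of Theorem C}

By Theorems A and B, it suffices to know Kato's main conjecture for $V$ in each case.

In case (a), \cite[Theorem A]{Xu} gives the integral main conjecture over $\Q_\infty$ for the ordinary Selmer group of $V(r-1)$. Its hypotheses on the Galois representation follow from large image. That statement is equivalent to Kato's by \cite[\S17.13]{Kato}. Since $r\equiv1\pmod{p-1}$, the representations $V(r-1)$ and $V$ lie on the same component. In case (b) we apply \cite[Theorem A]{CLW}, which is stated for the component of the central twist. In case (c) we apply \cite[Theorem 1.7]{FW}.

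Finally, suppose that $f$ has a non-split Steinberg prime $q$. Then $f$ has no complex multiplication, so almost all $\p$ have large image. Take such a $\p$ with $p\nmid N$ and $p>\max\{k,q\}+1$. The restriction $\bar\rho|_{G_{\Q_p}}$ is either irreducible, or the ratio of its two characters on inertia is $\bar\chi_{\mathrm{cyc}}^{\pm(k-1)}\neq\bar\chi_{\mathrm{cyc}}^{\pm1}$. If $\bar\rho$ is unramified at $q$, then by level lowering (\cite{Diamond}) $f$ is congruent modulo a prime above $\p$ to one of the finitely many eigenforms of weight $k$ and level $N/q$. This happens for finitely many $\p$ only. So (c) holds for all but finitely many $\p$. \qed

\begin{thebibliography}{99}

\bibitem{Beilinson} A. Beilinson, \emph{Height pairing between algebraic cycles}, in: $K$-theory, arithmetic and geometry, Lecture Notes in Math. 1289, Springer, 1987.

\bibitem{BDV} M. Bertolini, H. Darmon, R. Venerucci, \emph{Heegner points and Beilinson--Kato elements: a conjecture of Perrin-Riou}, Adv. Math. \textbf{398} (2022).

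\bibitem{BK} S. Bloch, K. Kato, \emph{$L$-functions and Tamagawa numbers of motives}, in: The Grothendieck Festschrift I, Birkh\"auser, 1990, 333--400.

\bibitem{BFH} D. Bump, S. Friedberg, J. Hoffstein, \emph{Nonvanishing theorems for $L$-functions of modular forms and their derivatives}, Invent. Math. \textbf{102} (1990), 543--618.

\bibitem{BKS} D. Burns, M. Kurihara, T. Sano, \emph{On derivatives of Kato's Euler system for elliptic curves}, J. Math. Soc. Japan \textbf{76} (2024).

\bibitem{Castella} F. Castella, \emph{Tamagawa number conjecture for CM modular forms and Rankin--Selberg convolutions}, arXiv:2407.11891.

\bibitem{CLW} F. Castella, Z. Liu, X. Wan, \emph{Kato's main conjecture for nonordinary modular forms}, arXiv:2608.29470.

\bibitem{DR} E. Da Ronche, \emph{Kolyvagin's conjecture for modular forms at non-ordinary primes}, preprint, 2025.

\bibitem{Diamond} F. Diamond, \emph{The refined conjecture of Serre}, in: Elliptic curves, modular forms and Fermat's last theorem, International Press, 1995.

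\bibitem{FPR} J.-M. Fontaine, B. Perrin-Riou, \emph{Autour des conjectures de Bloch et Kato: cohomologie galoisienne et valeurs de fonctions $L$}, in: Motives, Proc. Sympos. Pure Math. 55, Part 1, 1994, 599--706.

\bibitem{FW} O. Fouquet, X. Wan, \emph{The Iwasawa Main Conjecture for universal families of modular motives}, arXiv:2107.13726.

\bibitem{GZ} B. Gross, D. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. \textbf{84} (1986), 225--320.

\bibitem{Kato} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004), 117--290.

\bibitem{Kim} C.-H. Kim, \emph{The refined Tamagawa number conjectures for $\mathrm{GL}_2$}, with an appendix with R. Pollack, arXiv:2505.09121.

\bibitem{Kob} S. Kobayashi, \emph{The $p$-adic Gross--Zagier formula for elliptic curves at supersingular primes}, Invent. Math. \textbf{191} (2013), 527--629.

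\bibitem{LPV} M. Longo, M. R. Pati, S. Vigni, \emph{Kolyvagin's conjecture for modular forms}, arXiv:2412.02303.

\bibitem{LV} M. Longo, S. Vigni, \emph{The Tamagawa number conjecture and Kolyvagin's conjecture for motives of modular forms}, arXiv:2211.04907.

\bibitem{MT} B. Mazur, J. Tate, \emph{Refined conjectures of the ``Birch and Swinnerton-Dyer type''}, Duke Math. J. \textbf{54} (1987), 711--750.

\bibitem{Milne} J. S. Milne, \emph{Arithmetic duality theorems}, 2nd ed., 2006.

\bibitem{Miyake} T. Miyake, \emph{Modular forms}, Springer, 1989.

\bibitem{Nek92} J. Nekov\'a\v r, \emph{Kolyvagin's method for Chow groups of Kuga--Sato varieties}, Invent. Math. \textbf{107} (1992), 99--125.

\bibitem{Nek95} J. Nekov\'a\v r, \emph{On the $p$-adic height of Heegner cycles}, Math. Ann. \textbf{302} (1995), 609--686.

\bibitem{Nek00} J. Nekov\'a\v r, \emph{$p$-adic Abel--Jacobi maps and $p$-adic heights}, in: The arithmetic and geometry of algebraic cycles, CRM Proc. Lecture Notes 24, 2000, 367--379.

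\bibitem{Nek06} J. Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque \textbf{310} (2006).

\bibitem{OA} OpenAI, \emph{Exact Birch--Swinnerton-Dyer formula from low Selmer corank}, preprint, 2026, github.com/openai/math.

\bibitem{PR} B. Perrin-Riou, \emph{Points de Heegner et d\'eriv\'ees de fonctions $L$ $p$-adiques}, Invent. Math. \textbf{89} (1987), 455--510.

\bibitem{Ribet} K. Ribet, \emph{On $l$-adic representations attached to modular forms II}, Glasgow Math. J. \textbf{27} (1985), 185--194.

\bibitem{Saito} T. Saito, \emph{Modular forms and $p$-adic Hodge theory}, Invent. Math. \textbf{129} (1997), 607--620.

\bibitem{Scholl} A. Scholl, \emph{Motives for modular forms}, Invent. Math. \textbf{100} (1990), 419--430.

\bibitem{Shimura76} G. Shimura, \emph{The special values of the zeta functions associated with cusp forms}, Comm. Pure Appl. Math. \textbf{29} (1976), 783--804.

\bibitem{Shimura77} G. Shimura, \emph{On the periods of modular forms}, Math. Ann. \textbf{229} (1977), 211--221.

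\bibitem{SU} C. Skinner, E. Urban, \emph{The Iwasawa main conjectures for $\mathrm{GL}_2$}, Invent. Math. \textbf{195} (2014), 1--277.

\bibitem{Sweeting} N. Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, arXiv:2012.11771.

\bibitem{TW} R. Taylor, A. Wiles, \emph{Ring-theoretic properties of certain Hecke algebras}, Ann. of Math. \textbf{141} (1995), 553--572.

\bibitem{Thackeray} H. Thackeray, \emph{A BSD formula for high-weight modular forms}, J. Number Theory \textbf{234} (2022).

\bibitem{Xu} R. Xu, \emph{Zeta elements for $p$-ordinary modular forms over imaginary quadratic fields and applications}, arXiv:2609.38558.

\bibitem{Zhang} S.-W. Zhang, \emph{Heights of Heegner cycles and derivatives of $L$-series}, Invent. Math. \textbf{130} (1997), 99--152.

\end{thebibliography}

\end{document}
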